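# Points rational in their fibre at every level, and local systems of geometric origin

Claude

*Autonomous unpublished manuscript*

**Abstract**

Poonen showed that a dominant morphism $X\to S$ of varieties in characteristic zero has rational points in a dense set of closed fibres. We study the case where *all* closed fibres have such points. The morphisms considered form towers, which parametrize congruences modulo $p^n$ between a $p$-adic local system $\mathbb L$ on $S$ and the cohomology of a family of varieties. Over a number field or a $p$-adic field, under a condition on monodromy and Hodge–Tate weights which excludes Shimura type, we prove that $\mathbb L$ is then a pullback of that cohomology, after a generically finite base change. Over a $p$-adic field, the same method shows that such a local system is of geometric origin as soon as its stalks are realizations of motives; in Shimura type this is false. We also show that Poonen rings do not form an elementary class.

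**Résumé**

On considère la tour qui paramètre les congruences modulo $p^n$ entre un système local $p$-adique $\mathbb L$ et la cohomologie d'une famille de variétés, sur un corps de nombres ou un corps $p$-adique. Sous une condition qui exclut le type de Shimura, on montre que si toutes les fibres fermées ont des points rationnels, alors $\mathbb L$ provient de cette cohomologie après un changement de base génériquement fini. On montre aussi que la classe des anneaux de Poonen n'est pas élémentaire.

*AMS classification:* 14G05, 14F30, 14D07, 11F80.

## 1 Introduction

For a morphism $f:X\to S$, Moret-Bailly [20] denotes by $\mathrm{Rel}(f)$ the set of points $s\in S$ whose fibre has a $\kappa(s)$-rational point. We start from the following result.

**Theorem 1.1.** (Poonen [22]) *Let $f:X\to S$ be a dominant morphism of varieties in characteristic zero, with $\dim S\ge1$. The closed points of $S$ lying in $\mathrm{Rel}(f)$ are dense.* □

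In [20] this is extended to points of codimension one and to other base schemes. Thus the existence of many points in $\mathrm{Rel}(f)$ says nothing about $f$. Graber, Harris, Mazur and Starr [12] asked what follows, over a number field, when $\mathrm{Rel}(f)$ contains *every* closed point. If all subvarieties of the fibres are of general type, one expects a rational section. Over a curve, Bresciani [7] deduces this from the weak Bombieri–Lang conjecture.

We give an unconditional answer for a natural class of towers. Let $K$ be a number field or a $p$-adic field. Let $S$ and $M$ be smooth, geometrically connected $K$-varieties, with $\dim S\geq1$, carrying $\mathbb Z_p$-local systems $\mathbb L$ and $\mathbb H$. The case to keep in mind is that of the cohomology $\mathbb H$ of a family of varieties over $M$. Let $X_n\to S\times M$ be the finite étale scheme of injective homomorphisms $\mathbb L/p^n\to\mathbb H/p^n$, and let $f_n:X_n\to S$ be the projection. Consider the condition:

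**(R)** *There is an integer $d$ such that, for every $n$ and every closed point $s\in S$, the fibre $f_n^{-1}(s)$ has a point of degree $\le d$ over $\kappa(s)$.*

For $d=1$ this says that each $\mathrm{Rel}(f_n)$ contains all closed points.

Write $\mathfrak g(\mathbb L)$ for the Lie algebra of the geometric monodromy group. We say that a de Rham local system $\mathbb L$ has *level $>1$* if $\mathfrak g(\mathbb L)$ is semisimple and acts absolutely irreducibly, and every nontrivial constituent of $\mathrm{End}(\mathbb L)$ has a Hodge–Tate weight $\le-2$; see 2.3. Over a number field, we require this at one place above $p$.

**Theorem 1.2.** *Assume that $\mathbb L$ and $\mathbb H$ have the same rank, that $\mathbb H$ is de Rham, that $\det\mathbb H$ has finite geometric monodromy, and that* (R) *holds. Then $\mathbb L$ is de Rham. If it has level $>1$, there are a dominant, generically finite $K$-morphism $S'\to S$, a morphism $\phi:S'\to M^+$, and an isomorphism of $\mathbb Z_p$-local systems*
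$$\mathbb L|_{S'}\simeq\phi^*\mathbb H .$$

Here $M^+$ is a partial compactification of a finite étale cover of $M$, to which $\mathbb H$ extends (5.1). When $M$ is proper, the conclusion is that the whole tower $(X_n)$ has a multisection. The hypotheses on $\mathbb H$ hold for the cohomology of any smooth projective family.

Over a $p$-adic field there is a version in which no family is fixed.

**Theorem 1.3.** *Let $K$ be $p$-adic and let $\mathbb L$ be de Rham of level $>1$. Assume that for every closed point $s$, the representation $\mathbb L_s\otimes\mathbb Q_p$ becomes, over a finite extension, the realization of a pure motive. Then, after a dominant generically finite base change, $\mathbb L\otimes\mathbb Q_p$ is the realization of a family of pure motives.*

Without assumptions on rank or level, we obtain a dichotomy.

**Theorem 1.4.** *Assume that $\mathfrak g(\mathbb L)$ is semisimple, that $\mathbb H$ is a lattice in a sum of local systems $R^ih_*\mathbb Q_p(j)$ with $h$ smooth and projective, and that* (R) *holds. Then $\mathbb L$ is de Rham. Each simple ideal $\mathfrak n$ of $\mathfrak g(\mathbb L)$, viewed as a local system on a finite étale cover of $S$, satisfies at least one of the following:*

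*(a) $\mathfrak n$ is of geometric origin over $\overline K$;*

*(b) the Hodge–Tate weights of $\mathfrak n$ lie in $\{-1,0,1\}$, and the multiplicity of $-1$ is at most $\dim M$.*

We call the condition on weights in (b) *Shimura type*. Over $p$-adic fields, (b) can hold without (a), and Theorems 1.2 and 1.3 fail in Shimura type (Example 6.6).

**Corollary 1.5.** *Assume that $\mathfrak g(\mathbb L)$ is a full symplectic or orthogonal Lie algebra.*

*(1) Fix $a\ge2$ and $b\ge a+2$, with $(a,b)\neq(2,4)$. Suppose that for all $n$ and all closed $s$, the module $\mathbb L_s/p^n$ is the reduction of the primitive cohomology of a smooth hypersurface of dimension $a$ and degree $b$ over $\kappa(s)$. Then the conclusion of 1.2 holds for the universal hypersurface. In particular $\mathbb L$ is of geometric origin.*

*(2) Fix $g\ge4$ and assume $\mathfrak g(\mathbb L)$ symplectic. Suppose that for all $n$ and all closed $s$, the module $\mathbb L_s/p^n$ is the first cohomology modulo $p^n$ of a smooth projective curve of genus $g$ over $\kappa(s)$. Then, after a dominant generically finite base change, $\mathbb L$ is the first cohomology of a family of such curves.*

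These statements are in the direction of the relative Fontaine–Mazur conjecture [19, 21]. The closest results known to me are those of Snowden–Tsimerman [24], Krishnamoorthy–Yang–Zuo [16] and Krishnamoorthy–Lam [15]. They concern ranks 2 and 3, assume infinite monodromy at a cusp, and use the Langlands correspondence to construct abelian schemes. Our hypotheses bear on stalks instead, and there is no restriction on the rank or on the boundary.

Two problems are not settled here: the general case of Shimura type over number fields, and the question of [12] for a single morphism $f_n$.

The proofs rely on closed points of large degree. A coincidence between two stalks is given by a map of $\varphi$-modules, and such maps depend on a bounded number of parameters in $\mathbb Q_p$. This bound is borrowed from Lawrence–Venkatesh [18]. The points of $S$ over a large $p$-adic field depend on many more parameters, so one map must persist along an analytic germ dominating $S$. The Ax–Schanuel argument of [5] and Griffiths transversality then make the coincidence algebraic. The use of transversality in higher level follows Baldi–Klingler–Ullmo [2]; for related $p$-adic results see Howe–Klevdal [14].

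### 1.6 Plan of the paper

Section 2 collects the $p$-adic Hodge theory that we need and defines the level. Section 3 contains the argument over $\mathbb C$. In §4 we pass from points to analytic germs, and in §5 from congruences to maps of $\varphi$-modules. The results above are proved in §6. Section 7 is independent of the others. It answers a question of [20, 4.1.9 (3)] by showing that Poonen rings do not form an elementary class.

### 1.7 Notation and conventions

A $p$-adic field is a finite extension of $\mathbb Q_p$ inside $\overline{\mathbb Q}_p$. We fix a field isomorphism $\overline{\mathbb Q}_p\simeq\mathbb C$, so every complex variety is defined over a $p$-adic field. We embed $B_{\rm st}$ in $B_{\rm dR}$ by the convention $\log p=0$.

Local systems over $\mathbb Z_p$ are torsion-free, and $\mathbb L_{\mathbb Q}=\mathbb L\otimes\mathbb Q_p$. "Geometric" refers to the algebraic closure of the ground field. Monodromy groups are Zariski closures. The algebra $\mathfrak g(\mathbb L)$ is normalized by the arithmetic fundamental group, so it is a local subsystem of $\mathrm{End}(\mathbb L_{\mathbb Q})$. We write $\mathrm{End}^0$ for endomorphisms of trace zero.

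A *filtered connection* is an algebraic vector bundle with an integrable connection and a filtration by subbundles satisfying Griffiths transversality. For a connection $E$, we denote by $\mathfrak g(E)\subset\mathrm{End}(E)$ the horizontal subbundle given by the Lie algebra of its differential Galois group.

Geometric origin is meant in the sense of [3, 6.2.4], constituent by constituent. It is preserved by pullbacks, direct images, tensor operations and nearby cycles. A semisimple local system of geometric origin is generically a summand of the cohomology of a smooth projective family. Hence its monodromy algebra is semisimple [8, 4.2.9].

## 2 De Rham local systems

In this section $k$ is a $p$-adic field and $X$ is a smooth, geometrically connected $k$-variety.

### 2.1 Known results

**(H1)** [19], [9, Theorem 1.1]. A local system on $X$ which is de Rham at one closed point is de Rham. There is an exact tensor functor $D$ from de Rham local systems to filtered connections with regular singularities. It commutes with pullback and equals $D_{\rm dR}$ at closed points. Moreover
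$$\dim_{\mathbb Q_p}H^0(X_{\bar k},\mathbb V)=\dim_kH^0_{\rm dR}(X,D(\mathbb V)).$$
The *weights* of $\mathbb V$ are the integers $i$ with $\mathrm{gr}^iD(\mathbb V)\ne0$.

**(H2)** [23, §§7 and 9]; see also [4, §3]. Let $\mathbb V$ be de Rham and $x\in X(k)$. There are a polydisc $B$ around $x$, a finite extension $k_1/k$, and a $\varphi$-module $\Delta$ over the maximal unramified subfield of $k_1$, with the following properties.

- The connection $D(\mathbb V)$ is trivial on $B_{k_1}$, and its space of horizontal sections is $\Delta\otimes k_1$.
- For each $y\in B(k_1)$, the representation $\mathbb V_y$ is semistable, and evaluation at $y$ identifies $\Delta$ with $D_{\rm st}(\mathbb V_y)$.

These properties persist when $k_1$ is enlarged.

**(H3)** [9, Theorem 1.3]. The nearby cycles of a de Rham local system at a puncture of a smooth curve form a de Rham representation, with the same weights.

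### 2.2 Comparison of monodromy algebras

We need the following auxiliary comparison, and include a proof.

**Proposition 2.2.1.** *Let $\mathbb V$ be a de Rham $\mathbb Q_p$-local system with $\mathfrak g(\mathbb V)$ semisimple. Then $\mathfrak g(D(\mathbb V))=D(\mathfrak g(\mathbb V))$. In particular, the connection $D(\mathbb V)$ is semisimple.*

*Proof.* Pass to a finite étale cover and enlarge $k$. We may then assume that the geometric monodromy group $G$ is connected, that a lattice in $\mathbb V$ is trivial modulo $2p$, and that $X$ has a rational point $x$.

Every sum $T$ of tensor spaces on $\mathbb V$ and its dual splits, as a local system, as $T^G\oplus T'$. The first summand comes from $\operatorname{Spec}k$, so $D(T^G)$ is a trivial connection. Let $G'\subset GL(D(\mathbb V)_x)$ be the group fixing all the spaces $D(T^G)_x$ pointwise. It contains the differential Galois group. The reductive group $G$ is the fixer of its invariant tensors, so $G$ and $G'$ are identified over $B_{\rm dR}$. Thus $\operatorname{Lie}G'=D(\mathfrak g(\mathbb V))_x$.

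By Chevalley's theorem, the differential Galois group is the stabilizer of a line in some $D(T)_x$. It suffices to show that $D(T')$ contains no horizontal line subbundle, even after a finite extension of $k$. The line in question will then lie in $D(T^G)_x$ and be fixed by $G'$.

Suppose that $A\subset D(T')$ is such a subbundle. By the Lefschetz theorem for fundamental groups, we may assume that $X$ is a curve, with smooth completion $\overline X$. The local monodromies are quasi-unipotent and trivial modulo $2p$, hence unipotent. By [9, Theorem 1.7 and §3.2], the direct image of $T'\otimes\mathcal O\mathbb B_{\rm dR,\log}$ is a filtered bundle on $\overline X$ which extends $D(T')$ and has nilpotent residues. Extend $A$ to a line subbundle of it. The residues of $A$ vanish, so $\deg A=0$.

Let $i$ be maximal with $A\subset\mathrm{Fil}^i$. On the pro-Kummer-étale site of $\overline X$ we get a nonzero map
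$$A\longrightarrow T'\otimes\mathrm{gr}^i\mathcal O\mathbb B_{\rm dR,\log}.$$
Since $\nabla A\subset A\otimes\Omega^1(\log)$, its image is killed by $\mathrm{gr}\nabla$. By the graded Poincaré lemma [9, §2.4], this image lies in $T'\otimes\widehat{\mathcal O}(i)$.

As $\deg A=0$, there is a continuous character $\chi:\pi_1(\overline X_{\mathbb C_p})\to\mathbb C_p^\times$ with $A\otimes\widehat{\mathcal O}\simeq\chi\otimes\widehat{\mathcal O}$ over $\mathbb C_p$ [13]. On the universal profinite Kummer-étale cover of $\overline X_{\mathbb C_p}$, the global sections of $\widehat{\mathcal O}$ are the constants, by the primitive comparison theorem [10, Theorem 6.2.1]. We therefore obtain a nonzero equivariant map $\chi\to T'\otimes\mathbb C_p$. This is impossible, because $G$ is connected and semisimple and has no invariants in $T'$. □

### 2.3 The level

Let $\mathbb L$ be de Rham, with $\mathfrak g(\mathbb L)$ semisimple and acting absolutely irreducibly. Fix a closed point $x$, and put $V=\mathbb L_x\otimes\mathbb C_p$ and $\mathfrak g_x=\mathfrak g(\mathbb L)_x\otimes\mathbb C_p$.

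The Hodge–Tate grading of $V$ normalizes $\mathfrak g_x$. Up to a shift, it is therefore given by the eigenvalues of an element $h\in\mathfrak g_x$. In particular, every $\mathfrak g_x$-submodule of $\mathrm{End}(V)$ is graded.

**Definition 2.3.1.** *We say that $\mathbb L$ has* level $>c$ *if, for some $x$, every nonzero $\mathfrak g_x$-submodule of $\mathrm{End}^0(V)$ has a weight $<-c$.*

**Lemma 2.3.2.** *If $\mathbb L$ has level $>c$, then every horizontal section of $\mathrm{End}^0D(\mathbb L)$ over an open ball of $X(\mathbb C)$ which lies in $\mathrm{Fil}^{-c}$ is zero.*

*Proof.* Let $\mathfrak a$ be the annihilator of the subconnection of the dual generated by $(\mathrm{Fil}^{-c})^\perp$. It is a horizontal subbundle of $\mathrm{Fil}^{-c}$, defined over $k$, and it contains every section as in the statement. By 2.2.1, $\mathfrak a_x$ is stable under $D(\mathfrak g(\mathbb L))_x$. Its associated graded gives a $\mathfrak g_x$-submodule of $\mathrm{End}^0(V)$ with all weights $\ge-c$. So $\mathfrak a=0$. □

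**Examples 2.3.3.** (1) Suppose that each simple factor of $\mathfrak g_x$ has a short root $\alpha$ with $\alpha(h)\ge2$. Then $\mathbb L$ has level $>1$, since the weights of a nontrivial representation of an adjoint group include the short roots of some factor. In the simply laced case, the condition says that no factor has all its weights in $\{-1,0,1\}$.

(2) Let $\mathfrak g_x$ be $\mathfrak{sp}(V)$ with $\dim V\ge4$, or $\mathfrak{so}(V)$ with $\dim V\ge5$. Let $h_1\ge h_2\ge\cdots$ be the eigenvalues of $h$, counted with multiplicity. The two constituents of $\mathrm{End}^0(V)$ have lowest weights $-2h_1$ and $-h_1-h_2$. So the level is $>c$ exactly when $h_1+h_2>c$.

## 3 Transversality and the Ax–Schanuel argument

Let $S$ and $M$ be smooth connected complex varieties with filtered connections $E$ and $H$. Let $U\subset S(\mathbb C)$ be an open ball and $\psi:U\to M(\mathbb C)$ a holomorphic map. Suppose given a horizontal filtered map
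$$\iota:E|_U\longrightarrow\psi^*H .$$

Let $W\subset S\times M$ be the Zariski closure of the graph of $\psi$. It is irreducible and dominates $S$. Let $G$ be the differential Galois group of $E\oplus H$ on the smooth locus $W^{\rm sm}$, and $\mathfrak g$ its Lie algebra. Choose a ball $U'\subset U$ over which the graph lies in $W^{\rm sm}$. We view each $\xi=(\xi_E,\xi_H)\in\mathfrak g$ as a horizontal section over $U'$, and put
$$\xi\cdot\iota=\xi_H\,\iota-\iota\,\xi_E .$$

**Proposition 3.1.** *For every $\xi\in[\mathfrak g,\mathfrak g]$, the section $\xi\cdot\iota$ lies in $\mathrm{Fil}^{-1}\mathrm{Hom}(E,\psi^*H)$. At a general point of $U'$, these sections span a subspace of $\mathrm{gr}^{-1}$ of dimension at most $\dim M$.*

*Proof.* Choose a horizontal frame of $E\oplus H$ along the graph over $U'$. It defines a connected manifold $\Gamma$ in the frame bundle. The Zariski closure $P$ of the horizontal leaf containing $\Gamma$ is a $G$-torsor over $W^{\rm sm}$ in which every leaf is Zariski dense. Let $\Omega$ be its $\mathfrak g$-valued connection form, so that $d\Omega+\frac12[\Omega,\Omega]=0$.

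Let $Z$ be a smooth dense open subset of the Zariski closure of $\Gamma$ on which $\Omega|_Z$ has constant rank. We first follow the argument of [5].

*The subspace $\Omega(T_zZ)\subset\mathfrak g$ does not depend on $z$.* If a vector field $\theta$ on $Z$ satisfies $\Omega(\theta)=0$, then Cartan's formula shows that the Lie derivative of $\Omega|_Z$ along $\theta$ vanishes. So the differential of the algebraic map $z\mapsto\Omega(T_zZ)$ kills $\ker\Omega|_Z$. This map is therefore constant along $\Gamma\cap Z$, which is Zariski dense in $Z$. Call its value $\mathfrak h$. The structure equation shows that $\mathfrak h$ is a Lie subalgebra.

*We have $\mathfrak h\supset[\mathfrak g,\mathfrak g]$.* Let $G_1$ be the smallest algebraic subgroup of $G$ whose Lie algebra contains $\mathfrak h$. The image of $Z$ in $P/G_1$ is tangent to the horizontal distribution and dominates $W$. Hence it is generically a union of open pieces of leaves. The closure of $Z\cdot G_1$ then contains a leaf and has dimension $\dim W+\dim G_1$. It must equal $P$, so $\operatorname{Lie}G_1=\mathfrak g$. A Lie algebra and its algebraic hull have the same derived algebra, whence $[\mathfrak g,\mathfrak g]=[\mathfrak h,\mathfrak h]\subset\mathfrak h$.

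We now use the filtrations. Along $\Gamma$, the map $\iota$ is a constant matrix $\iota_0$. This matrix defines an algebraic section of $\mathrm{Hom}(E,H)$ over $P$, with $\nabla\iota_0=\Omega\cdot\iota_0$. It lies in $\mathrm{Fil}^0$ along $\Gamma$, hence along $Z$. For $\tau\in T_zZ$, Griffiths transversality gives
$$\Omega(\tau)\cdot\iota_0\in\mathrm{Fil}^{-1}.$$
The class of this element modulo $\mathrm{Fil}^0$ is computed by $\mathrm{gr}\nabla$. It depends only, and linearly, on the image of $\tau$ in $T(S\times M)$.

Take $z\in\Gamma\cap Z$ and $\xi\in[\mathfrak g,\mathfrak g]$, and write $\xi=\Omega(\tau)$. The space $T_z\Gamma$ is killed by $\Omega$ and maps isomorphically onto the tangent space of $S$. So we may choose $\tau$ with zero image in that tangent space. Both assertions follow at such points $z$, and the first extends to $U'$ by continuity. □

## 4 From points to analytic germs

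**Definition 4.1.** *Let $V$ and $V'$ be de Rham representations. A* $\varphi$-embedding *of $V$ in $V'$ is a map of $\varphi$-modules $D_{\rm st}(V)\to D_{\rm st}(V')$, over some finite extension where both are semistable, which induces a filtered map on $D_{\rm dR}$ that is injective on graded pieces.*

We require no compatibility with the monodromy operators. An injective map of representations of an open subgroup gives a $\varphi$-embedding.

**Proposition 4.2.** *Let $k$ be a $p$-adic field and $S$ a smooth connected $k$-variety of dimension $e\ge1$. Let $\mathbb L$ be de Rham of rank $r$ on $S$. Let $(M_\alpha,\mathbb H_\alpha)$ be a countable family of smooth $k$-varieties with de Rham local systems of rank $\le r'$. Let $k'/k$ be a finite extension such that $S(k')\neq\emptyset$ and*
$$[k':\mathbb Q_p]>rr' .$$
*For each $s\in S(k')$, suppose given an index $\alpha$, a point $m_s\in M_\alpha(\bar k)$, and a $\varphi$-embedding $q_s$ of $\mathbb L_s$ in $\mathbb H_{\alpha,m_s}$.*

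*Then for some $s$ there are a ball $U\subset S(\mathbb C)$ around $s$, a holomorphic map $\psi:U\to M_\alpha(\mathbb C)$ with $\psi(s)=m_s$, and a horizontal filtered map*
$$\iota:D(\mathbb L)|_U\to\psi^*D(\mathbb H_\alpha)$$
*which is injective on graded pieces and has value $q_s$ at $s$.*

*Proof.* Put $N=[k':\mathbb Q_p]$. Fix a polydisc $B$ around a $k'$-point of $S$ as in (H2). Then $B(k')$ is a $\mathbb Q_p$-manifold of dimension $eN$.

By (H2) and second countability, there are countably many triples $(\alpha,k_1,B_1)$ with the following properties. The field $k_1$ is finite over $k'$, and $B_1$ is a polydisc in $M_{\alpha,k_1}$. Property (H2) holds over $k_1$ for both $B$ and $B_1$, with $\varphi$-modules $\Delta$ and $\Delta_1$. Finally, for each $s\in B(k')$, there is a triple such that $m_s\in B_1(k_1)$ and $q_s$ is defined over $k_1$.

For such a triple, put $Q=\mathrm{Hom}_\varphi(\Delta,\Delta_1)$. This is a $\mathbb Q_p$-vector space of dimension at most $rr'$, *whatever the degree of $k_1$*. Each $q\in Q$ defines a horizontal section of $\mathrm{Hom}(D(\mathbb L),D(\mathbb H_\alpha))$ on $B\times B_1$. Let
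$$\Theta\subset Q\times B(k')\times B_1(k_1)$$
be the set of $(q,s,m)$ such that $q$ is filtered at $(s,m)$. It is defined by $\mathbb Q_p$-analytic equations.

We can write $\Theta$ as a countable union of $\mathbb Q_p$-manifolds on which the projections to $Q$ and to $B(k')$ have constant rank. To see this, work on polydiscs, remove singular loci and loci where a rank drops, and use Noetherian induction in Tate algebras.

The pieces which are not submersive over $B(k')$ have meagre image. By Baire's theorem, one of the given points $(q_s,s,m_s)$ lies on a submersive piece $\Theta_0$. The fibre $\Theta_1$ of $\Theta_0\to Q$ through this point has codimension at most $rr'$. So the differential of $\Theta_1\to B(k')$ has rank at least
$$eN-rr'>(e-1)N$$
over $\mathbb Q_p$. Its image lies in no $k'$-hyperplane.

We can therefore find a $\mathbb Q_p$-analytic map $t\mapsto(s(t),m(t))$ from a neighbourhood of $0$ in $\mathbb Q_p^e$ to $\Theta_1$, centred at $(s,m_s)$, such that the vectors $\partial s/\partial t_i(0)$ form a basis over $k'$. Its coordinates are power series with coefficients in $k_1$. The statement that $q_s$ is filtered along it is an identity of formal power series. Inverting $s(t)$ formally, we obtain a formal map from $(S,s)$ to $(M_\alpha,m_s)$ along whose graph the horizontal section with initial value $q_s$ is filtered.

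Now pass to $\mathbb C$. The connections are algebraic, so this horizontal section converges near $(s,m_s)$, and being filtered is a complex analytic condition. Artin's approximation theorem [1] replaces the formal solution by a convergent one, $\psi$, with the same value at $s$. Injectivity on graded pieces holds at $s$, hence on a small ball. □

## 5 Limits of congruences

We return to the notation of the introduction, and assume that $\mathbb H$ is de Rham. The points supplied by (R) may tend to the boundary of $M$. We account for this by introducing finitely many further local systems.

### 5.1 The boundary

Replace $M$ by a finite étale cover on which $\mathbb H/2p$ is trivial. This only changes $d$ in (R). Choose a smooth compactification $\overline M$ whose boundary has strict normal crossings. All local monodromies are unipotent.

Let $M^+$ be the complement in $\overline M$ of the boundary components with nontrivial monodromy. By purity, $\mathbb H$ extends to $M^+$.

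Cover the strata of $\overline M$, including $M$ itself, by finitely many smooth connected affine varieties $T$ of the following kind. In a neighbourhood of $T$, the boundary is $z_1\cdots z_a=0$ and $T$ is $z_1=\dots=z_a=0$. By Abhyankar's lemma, the restriction of $\mathbb H$ to the punctured formal neighbourhood of $T$ comes from a local system $\mathbb H_T$ on
$$M_T=T\times\mathbb G_m^a,\qquad \dim M_T=\dim M .$$
It is described by the nearby cycles $\Psi=\mathbb H_T|_{T\times\{1\}}$, together with equivariant maps $N_i:\mathbb Q_p(1)\to\mathrm{End}(\Psi_{\mathbb Q})$ whose values are commuting nilpotent endomorphisms. If all $N_i$ vanish, then $T\subset M^+$ and $\mathbb H_T$ is the pullback of $\mathbb H|_T$.

Let $t$ be a point of $T$ over a $p$-adic field, and $c=(c_i)$ a Galois cocycle with values in $\mathbb Z_p(1)^a$. Denote by $\Psi_t^c$ the module $\Psi_t$ with the twisted action
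$$\sigma\longmapsto\exp\Big(\sum_iN_i(c_i(\sigma))\Big)\circ\sigma .$$
If $c(u)$ is the Kummer cocycle of $u\in\mathbb G_m^a$, then $\Psi_t^{c(u)}$ is the stalk of $\mathbb H_T$ at $(t,u)$.

The representation $\Psi_t$ is that of nearby cycles on a smooth curve through $t$ on which all the $z_i$ equal one uniformizer. By (H3) and (H1), $\mathbb H_T$ is de Rham, with the same weights as $\mathbb H$.

### 5.2 Passing to the limit

Let $k=K$ if $K$ is $p$-adic. Otherwise let $k$ be a completion of $K$ at a place above $p$.

**Proposition 5.2.1.** *Assume* (R). *Then $\mathbb L$ is de Rham over $k$. For every finite extension $k'/k$ and every $s\in S(k')$, there are a stratum $T$, a point $m_s\in M_T(\bar k)$, and a $\varphi$-embedding $q_s$ of $\mathbb L_s$ in $\mathbb H_{T,m_s}$.*

*If all $N_i$ vanish on $T$, then $q_s$ is induced by a map of lattices which is injective modulo $p$ and equivariant under an open subgroup of the Galois group.*

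*Proof.* First, (R) holds over $k$. Indeed, if $K$ is a number field, the points algebraic over $K$ are dense in $S(k')$, and the Galois module $\mathbb L_s/p^n$ is locally constant in $s$.

Let $k''$ be the compositum of the extensions of $k'$ of degree $\le d$. It is a $p$-adic field. For each $n$ there are a point $m_n\in M(k'')$ and an equivariant injection $\mathbb L_s/p^n\to\mathbb H_{m_n}/p^n$.

The spaces $\overline M(k'')$ and $H^1(k'',\mathbb Z_p(1))$ are compact. Passing to a subsequence, we may assume that $m_n$ tends to a point $t\in T(k'')$, and that the Kummer classes of $(z_1(m_n),\dots,z_a(m_n))$ tend to the class of a cocycle $c$.

Fix $j$. On a punctured étale neighbourhood of $t$, the sheaf $\mathbb H/p^j$ is the pullback by $(z_1,\dots,z_a)$ of the restriction of $\mathbb H_T/p^j$ to $\{t\}\times\mathbb G_m^a$. For large $n$, the point $m_n$ lifts to this neighbourhood. Hence $\mathbb H_{m_n}/p^j\simeq\Psi_t^c/p^j$ for large $n$. An inverse limit of nonempty finite sets now gives an equivariant map
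$$\mathbb L_s\longrightarrow\Psi^c_t$$
which is injective modulo $p$. If all $N_i$ vanish, we are done, with $m_s=(t,1)$.

In general, $c$ need not be the Kummer class of a point. However, over a finite extension and with coefficients in $\mathbb Q_p$, it can be written up to a coboundary as
$$c_i=c(u_i)+a_i\,c(p),$$
with $u_i$ a unit and $a_i\in\mathbb Q_p$. Put $N=\sum a_iN_i$. Let $\tau$ be a generator of $\mathbb Z_p(1)\subset B_{\rm cris}$, and let $\ell=\log[p^\flat]\in B_{\rm st}$. We have $\sigma(\ell)=\ell+c(p)(\sigma)$. It follows that
$$\exp\big((\ell/\tau)\,N(\tau)\big):\ \Psi_t^{c}\otimes B_{\rm st}\longrightarrow\Psi_t^{c(u)}\otimes B_{\rm st}$$
is a Galois-equivariant isomorphism. The element $\ell/\tau$ is fixed by $\varphi$ and lies in $B_{\rm dR}^+$. So this isomorphism commutes with $\varphi$, and induces a filtered isomorphism over $B_{\rm dR}$.

Thus $\Psi_t^c$ is de Rham, with the same filtered $\varphi$-module as the stalk of $\mathbb H_T$ at $m_s=(t,u)$. This gives $q_s$. It also shows that $\mathbb L_s$ is de Rham, and then so is $\mathbb L$ by (H1). □

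## 6 Proofs of the main results

### 6.1 Algebraization

Suppose that Proposition 4.2 has been applied. Write $(M_0,\mathbb H_0)$ for the member of the family that it selects, and put $E=D(\mathbb L)$ and $H=D(\mathbb H_0)$. We have a point $s$ with data $m_s$, $q_s$, $\psi$, $\iota$. Let $W$ and $\mathfrak g$ be as in §3.

Since $W$ dominates $S$, pulling back to $W$ changes neither $\mathfrak g(\mathbb L)$ nor $\mathfrak g(E)$. If $\mathfrak g(\mathbb L)$ is semisimple, then by 2.2.1 the algebra $[\mathfrak g,\mathfrak g]$ surjects onto $\mathfrak g(E)=D(\mathfrak g(\mathbb L))$.

In the next two lemmas we assume that $\mathbb L$ and $\mathbb H_0$ have the same rank $r$. Then $\iota$ is a filtered isomorphism.

**Lemma 6.1.1.** *If $\mathbb L$ has level $>1$, then $E$ and $H$ are isomorphic as $[\mathfrak g,\mathfrak g]$-modules.*

*Proof.* For $\xi\in[\mathfrak g,\mathfrak g]$, consider $\iota^{-1}\xi_H\iota-\xi_E$. It is a horizontal section of $\mathrm{End}^0E$ over a ball of $S(\mathbb C)$. It lies in $\mathrm{Fil}^{-1}$ by 3.1, so it vanishes by 2.3.2. □

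**Lemma 6.1.2.** *Assume that $\mathbb L$ has level $>0$, that $\det\mathbb H_0$ has finite geometric monodromy, and that $E$ and $H$ are isomorphic as $[\mathfrak g,\mathfrak g]$-modules.*

*Then there are a smooth connected variety $\widetilde W$, proper and generically finite onto $W$, and a geometric isomorphism $j:\mathbb L_{\mathbb Q}\to\mathbb H_{0,\mathbb Q}$ on $\widetilde W$, unique up to a scalar. Moreover, there is a point $w\in\widetilde W$ above $(s,m_s)$ such that $q_s\in D_{\rm dR}(\mathbb Q_p\,j_w)$.*

*Proof.* The algebra $[\mathfrak g,\mathfrak g]$ acts irreducibly on $E$. So its invariants in $\mathrm{Hom}(E,H)$ form a horizontal line subbundle $A$ on a resolution of $W$, and $H\simeq E\otimes A$. Taking determinants shows that $A$ has finite monodromy. Let $\widetilde W$ be a finite étale cover of the resolution on which $A$ is trivial.

By (H1), the geometric homomorphisms $\mathbb L_{\mathbb Q}\to\mathbb H_{0,\mathbb Q}$ on $\widetilde W$ form a line $\mathbb Q_pj$, and $D(\mathbb Q_pj)=A$. By irreducibility, $j$ is an isomorphism. Since $E$ and $H$ have the same weights, $A$ has weight $0$. Hence a horizontal generator $j_{\rm dR}$ of $A$ is a filtered isomorphism.

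Over a ball where the graph of $\psi$ lifts to $\widetilde W$, the section $j_{\rm dR}^{-1}\iota$ of $\mathrm{End}\,E$ is horizontal and lies in $\mathrm{Fil}^0$. By 2.3.2 it is a scalar. So $\iota(u)\in A$ above all points $u$ of a dense subset of $U$. Let $u$ tend to $s$. By properness, a subsequence of the lifts converges to a point $w$ above $(s,m_s)$, and $q_s=\iota(s)\in A_w$. □

If $q_s$ is induced by a map of Galois representations, the last assertion says that this map is a multiple of $j_w$, because $D_{\rm dR}$ is exact and faithful.

### 6.2 Proof of Theorem 1.2

By 5.2.1, $\mathbb L$ is de Rham. Take for $k$ a field as in 5.2 over which $\mathbb L$ has level $>1$. By 5.2.1 again, Proposition 4.2 applies to the finite family $(M_T,\mathbb H_T)$, for any sufficiently large $k'$. A power of $\det\mathbb H$ is geometrically constant, and so is the same power of $\det\mathbb H_T$. Lemmas 6.1.1 and 6.1.2 give a geometric isomorphism $j:\mathbb L_{\mathbb Q}\to\mathbb H_{T,\mathbb Q}$ on $\widetilde W$.

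The $N_i$ give nilpotent geometric endomorphisms of $\mathbb H_{T,\mathbb Q}$. By Schur's lemma they vanish. Hence $T\subset M^+$, and $\mathbb H_T$ is the pullback of $\mathbb H$.

By 5.2.1, $q_s$ is now induced by an isomorphism of lattices. After rescaling $j$, this isomorphism is $j_w$. So $j$ is an isomorphism of lattices at one point, hence everywhere. Restrict to a subvariety $S'\subset\widetilde W$ which is dominant and generically finite over $S$. This gives $S'$, $\phi$ and $j$ over $\bar k$.

If $K$ is a number field, spread out $S'$ and its maps to $S$ and $M^+$ over a finitely generated $\overline K$-algebra. The resulting family is topologically locally trivial over a dense open subset of the base. The two local systems therefore remain isomorphic on a general closed fibre. In all cases we obtain $S'$, $\phi$ and $j$ over $\overline K$.

It remains to descend $j$. Let $K'/K$ be a finite extension over which $S'$ and $\phi$ are defined. Its Galois group acts on $\mathbb Z_pj$ through a character $\eta$. Choose $b\ge1$ such that $(\det\mathbb L)^b$ and $(\det\mathbb H)^b$ come from characters $\chi_{\mathbb L}$ and $\chi_{\mathbb H}$ of $\mathrm{Gal}(\overline K/K)$. Then $\eta^{rb}$ is the restriction of $\chi_{\mathbb H}/\chi_{\mathbb L}$.

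Apply (R) at one closed point. For each $n$, the character $\chi_{\mathbb H}/\chi_{\mathbb L}$ is trivial modulo $p^n$ on a subgroup whose index is bounded independently of $n$. So it has finite order, and so does $\eta$. Enlarging $K'$ completes the proof. □

### 6.3 Proof of Theorem 1.3

By the realization of a pure motive we mean a representation $\epsilon H^i(Y_{\overline K},\mathbb Q_p)(j)$, where $Y$ is smooth and projective and $\epsilon$ is an algebraic correspondence acting as an idempotent.

Each pair $(Y,\epsilon)$ is a fibre of a family of such pairs over a smooth $\mathbb Q$-variety. There are only countably many such families. Base change them to $K$, and retain those whose realization $\mathbb H_\alpha$ has the same rank as $\mathbb L$. These local systems are de Rham, and their determinants have finite geometric monodromy by [8, 4.2.9].

The given isomorphisms of stalks allow us to apply 4.2. Lemmas 6.1.1 and 6.1.2 give a geometric isomorphism $j:\mathbb L_{\mathbb Q}\to\mathbb H_\alpha$ on $\widetilde W$. Its stalk at $w$ is a multiple of one of the given isomorphisms, so it is fixed by an open subgroup of the Galois group. Hence $j$ is defined over a finite extension of $K$. We conclude by restricting to a subvariety of $\widetilde W$ which is dominant and generically finite over $S$. □

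### 6.4 Proof of Theorem 1.4

Condition (R) is preserved by finite étale covers of $S$ and by finite extensions of $K$. So we may assume that $\mathfrak n$ is a local system on $S$. Apply 5.2.1 and 4.2, and use the notation of 6.1, with $\mathbb H_0=\mathbb H_T$.

Let $\mathfrak k$ be the kernel of $\mathfrak g\to\mathfrak g(H)$. It identifies with an ideal of the semisimple algebra $\mathfrak g(E)$. In particular $\mathfrak k\subset[\mathfrak g,\mathfrak g]$.

*Suppose that $D(\mathfrak n)\subset\mathfrak k$.* For $\xi\in D(\mathfrak n)$ we have $\xi\cdot\iota=-\iota\,\xi_E$. Since $\iota$ is injective on graded pieces, composition with $\iota$ is a strict filtered injection $\mathrm{End}(E)\to\mathrm{Hom}(E,\psi^*H)$. Proposition 3.1 gives
$$D(\mathfrak n)\subset\mathrm{Fil}^{-1},\qquad \operatorname{rank}\mathrm{gr}^{-1}D(\mathfrak n)\le\dim M_T=\dim M .$$
The Killing form makes $\mathfrak n$ self-dual, so (b) holds.

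*Suppose that $D(\mathfrak n)\not\subset\mathfrak k$.* The connection $\mathfrak g(E)/\mathfrak k$ is a quotient of $\mathfrak g/\mathfrak k=\mathfrak g(H)\subset\mathrm{End}\,H$. So $D(\mathfrak n)$ and $\mathrm{End}\,H$ have a common constituent on $W^{\rm sm}$.

The geometric socle filtration of $\mathrm{End}(\mathbb H_{T,\mathbb Q})$ on $W^{\rm sm}$ is a filtration by de Rham local systems. Its graded pieces $\mathbb U$ are geometrically semisimple and of geometric origin. Hence $\mathfrak g(\mathbb U)$ is semisimple, and $D(\mathbb U)$ is a semisimple connection by 2.2.1. For one of these pieces there is therefore a nonzero horizontal map $D(\mathfrak n)\to D(\mathbb U)$.

By (H1), there is a nonzero geometric map $\mathfrak n\to\mathbb U$. It is injective, since $\mathfrak n$ is irreducible. So $\mathfrak n$ is of geometric origin on $W^{\rm sm}$. Restrict to a multisection over $S$, take the direct image, and specialize as in 6.2. This gives (a). □

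### 6.5 Proof of Corollary 1.5

(1) Let $M$ be the space of smooth hypersurfaces and $\mathbb H$ their primitive cohomology. By 5.2.1, $\mathbb L$ has the same weights as $\mathbb H$. In the notation of 2.3.3 (2), we have $h_1+h_2=a$ if $b\ge a+3$, and $h_1+h_2=a-1$ if $b=a+2$. So $\mathbb L$ has level $>1$, and Theorem 1.2 applies.

(2) After enlarging $K$, let $M$ be the moduli space of curves of genus $g$ with a symplectic level 3 structure. Then (R) holds. In 5.1, choose $\overline M$ mapping to the Deligne–Mumford compactification.

Here $h_1=h_2=1/2$, so $\mathbb L$ has level $>0$. The weight $-1$ occurs in $\mathfrak g(\mathbb L)$ with multiplicity
$$g(g+1)/2>3g-3=\dim M .$$
The proof of 1.4 therefore gives $\mathfrak k=0$. Thus $\mathfrak g$ acts faithfully on $H$, and a Levi subalgebra of $\mathfrak g$ has a factor mapping isomorphically to $\mathfrak g(E)=\mathfrak{sp}_{2g}$. As $H$ has rank $2g$, this factor acts on $H$ by the standard representation.

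So $H$ is irreducible, $[\mathfrak g,\mathfrak g]$ equals this factor, and $E\simeq H$ as $[\mathfrak g,\mathfrak g]$-modules. Lemma 6.1.2 applies, and the argument of 6.2 gives $\phi:S'\to M^+$ with $\mathbb L|_{S'}\simeq\phi^*\mathbb H$.

The points of $M^+\smallsetminus M$ correspond to reducible curves of compact type. In a family of such curves, the first cohomology splits after a finite cover. Since $\mathfrak g(\mathbb L)$ acts irreducibly, $\phi$ maps the generic point of $S'$ into $M$. □

### 6.6 An example in Shimura type

Let $M$ be a component of a Shimura curve attached to an indefinite quaternion algebra over $\mathbb Q$ ramified at $p$, with sufficiently small level prime to $p$. Let $\mathbb H$ be the rank 3 local system of traceless endomorphisms of the universal Tate module which commute with the quaternions. Its stalks are realizations of motives.

By the Čerednik–Drinfeld theorem [6], over a suitable $p$-adic field $K$, the curve $M$ is a quotient of Drinfeld's half-plane $\mathcal H$. The pullback of $\mathbb H$ to $\mathcal H$ is the adjoint local system of Drinfeld's tower. It is $SL_2(\mathbb Q_p)$-equivariant, its monodromy algebra is a form of $\mathfrak{sl}_2$, and its weights are $-1,0,1$.

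For each torsion-free cocompact lattice $\Lambda\subset SL_2(\mathbb Q_p)$, this local system descends to a local system $\mathbb L$ on the Mumford curve $S=\Lambda\backslash\mathcal H$. Since $\Lambda$ is torsion-free, each point of $S$ lifts to $\mathcal H$ without extending its residue field. So every stalk of $\mathbb L$ is a stalk of $\mathbb H$. In particular (R) holds with $d=1$.

Let $g\ge2$ be the genus of $S$. Moving the free generators of $\Lambda$ gives a family with $3g-3$ parameters in $\mathbb Q_p$, and $S$ determines the image of $\Lambda$ in $PGL_2$ up to conjugacy. We can therefore choose $\Lambda$ so that $S$ has generic moduli.

By Landesman–Litt [17, Corollary 1.2.7], a local system of geometric origin with infinite monodromy on such a curve has rank at least $2\sqrt{g+1}>3$. Hence $\mathbb L$ is not of geometric origin.

## 7 Poonen rings do not form an elementary class

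Recall from [20] that a domain $A$ is a *Poonen ring* if every dominant, finitely presented scheme over a nonempty open subset of $\operatorname{Spec}A$ has a point whose residue field is purely inseparable over that of its image. Condition (P1) of [20, 4.1.5] asks that each nonconstant polynomial over $A$ have a root in $\kappa(\mathfrak p)$ for a dense set of primes $\mathfrak p$. It implies that $A$ is a Poonen ring [20, 4.1.8].

**Proposition 7.1.** *There is a valuation ring $A$ which is not a Poonen ring, but which has an ultrapower satisfying* (P1). *Hence neither the class of Poonen rings nor the class of domains satisfying* (P1) *is elementary.*

*Proof.* Let $F\subsetneq\overline{\mathbb Q}$ be a pseudo algebraically closed field [11, 18.6.1]. Let $A\subset F$ be the ring of a valuation extending the $p$-adic one. The generic point of $\operatorname{Spec}A$ is open, and $F$ is not separably closed. So $A$ is not a Poonen ring.

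Let $A^*$ be a nonprincipal ultrapower of $A$ indexed by $\mathbb N$. It is a valuation ring, and its fraction field is again pseudo algebraically closed. By the Frey–Prestel theorem [11, 11.5.5], the henselization of this field at any nontrivial valuation is algebraically closed. So every nonzero prime of $A^*$ has algebraically closed residue field.

These primes are dense. Indeed, let $x=(x_n)\in A^*$ be nonzero, and put $y=(p\,x_n^n)$. Then $y$ is nonzero and is divisible by $px^i$ for every $i\in\mathbb N$. The radical of $yA^*$ is therefore a nonzero prime which does not contain $x$. Thus $A^*$ satisfies (P1). □

## References

[1] M. Artin, *On the solutions of analytic equations*, Invent. Math. 5 (1968).

[2] G. Baldi, B. Klingler, E. Ullmo, *On the distribution of the Hodge locus*, Invent. Math. 235 (2024).

[3] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

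[4] L. A. Betts, J. Stix, *Galois sections and $p$-adic period mappings*, arXiv:2204.13674.

[5] D. Blázquez-Sanz, G. Casale, J. Freitag, J. Nagloo, *A differential approach to Ax–Schanuel, I*, arXiv:2102.03384.

[6] J.-F. Boutot, H. Carayol, *Uniformisation $p$-adique des courbes de Shimura*, Astérisque 196–197 (1991).

[7] G. Bresciani, *A higher dimensional Hilbert irreducibility theorem*, Theorem B; quoted in *On the section conjecture over fields of finite type*, arXiv:1911.03234.

[8] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[9] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023); arXiv:1803.05786.

[10] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic adic spaces: some foundational results*, in *$p$-adic Hodge Theory, Singular Varieties, and Non-Abelian Aspects*, Springer, 2023.

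[11] M. Fried, M. Jarden, *Field Arithmetic*, 3rd ed., Springer, 2008.

[12] T. Graber, J. Harris, B. Mazur, J. Starr, *Jumps in Mordell–Weil rank and arithmetic surjectivity*, in *Arithmetic of Higher-Dimensional Algebraic Varieties*, Progr. Math. 226, Birkhäuser, 2004.

[13] B. Heuer, *A geometric $p$-adic Simpson correspondence in rank one*, arXiv:2207.13657.

[14] S. Howe, C. Klevdal, *Admissible pairs and $p$-adic Hodge structures II: the bi-analytic Ax–Lindemann theorem*, arXiv:2308.11064.

[15] R. Krishnamoorthy, Y. H. J. Lam, *Constructing abelian varieties from rank 3 Galois representations with real trace field*, arXiv:2403.18138.

[16] R. Krishnamoorthy, J. Yang, K. Zuo, *Constructing abelian varieties from rank 2 Galois representations*, arXiv:2208.01999.

[17] A. Landesman, D. Litt, *Geometric local systems on very general curves and isomonodromy*, J. Amer. Math. Soc. 37 (2024).

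[18] B. Lawrence, A. Venkatesh, *Diophantine problems and $p$-adic period mappings*, Invent. Math. 221 (2020).

[19] R. Liu, X. Zhu, *Rigidity and a Riemann–Hilbert correspondence for $p$-adic local systems*, Invent. Math. 207 (2017).

[20] L. Moret-Bailly, *Points rationnels dans leur fibre : compléments à un théorème de Poonen*, arXiv preprint, 2019.

[21] A. Petrov, *Geometrically irreducible $p$-adic local systems are de Rham up to a twist*, arXiv:2012.13372.

[22] B. Poonen, *Points having the same residue field as their image under a morphism*, J. Algebra 243 (2001).

[23] K. Shimizu, *A $p$-adic monodromy theorem for de Rham local systems*, Compos. Math. 158 (2022); arXiv:2003.10951.

[24] A. Snowden, J. Tsimerman, *Constructing elliptic curves from Galois representations*, arXiv:1708.02656.
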